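\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.} }{\hfill$\Box$\par\medskip}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Inc}{\mathrm{Inc}}
\newcommand{\entry}[1]{\par\vskip 10pt\noindent\underline{\large #1:}\par\nobreak\vskip 5pt\noindent}

\begin{document}

\title{From well-quasi-ordered sets to countably many better-quasi-ordered sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
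\maketitle

\begin{abstract}
Pouzet and Sauer proved that a well-quasi-ordered poset (wqo) $P$ is better-quasi-ordered (bqo) as soon as the set $S_\omega(P)$ of its strictly increasing sequences is bqo. We show that, with no assumption on $S_\omega(P)$, every wqo is a countable union of bqo's. This solves Bonnet's problem, also known as the Abraham--Bonnet--Kubi\'s conjecture. The pieces can be taken to be strengthenings of finite dimensional wqo's, which answers a question of Pouzet, and the result extends to all posets with no infinite antichain. We also strengthen the Pouzet--Sauer theorem itself: the order of a wqo is controlled by two ordinal-valued functions and the ideals of Cantor--Bendixson rank one.
\end{abstract}

\section{Introduction and presentation of the results}

\subsection{How to read this paper}

Definitions, notation and the classical facts that we quote are gathered in Section~\ref{sec:index}. A reader who knows wqo theory can go straight to the proofs. We work in ZFC.

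Section~\ref{sec:sigma} introduces $\sigma$-directed ideals and proves Theorem~\ref{thm:main}. Section~\ref{sec:rankone} deals with non-principal ideals and proves Theorem~\ref{thm:structure}. These two sections are independent of each other. Posets with no infinite antichain are treated in Section~\ref{sec:fac}, and Section~\ref{sec:examples} contains the examples which mark the limits of the results.

\subsection{Background}

Rado \cite{rado} found a wqo whose initial segments are not wqo under inclusion. The bqo's of Nash-Williams \cite{nw} form a class of wqo's in which this defect, and its transfinite iterates, cannot occur. It is natural to ask how far a wqo can be from a bqo. The main theorem of Pouzet and Sauer locates the difference in the increasing sequences.

\begin{theorem}[\cite{ps}]\label{thm:ps}
A wqo $P$ is bqo provided that $S_\omega(P)$ is bqo under domination.
\end{theorem}

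Their proof uses minimal bad maps on barriers. Carroy and Pequignot \cite{cp} later gave a topological proof that a wqo whose non-principal ideals are bqo is bqo. Pakhomov and Sold\`a \cite{pakh} detect the bqo property by means of iterated ideals.

Rado's poset shows that the hypothesis on $S_\omega(P)$ cannot simply be erased. What remains true without it is the subject of a problem of Bonnet, which motivated \cite{ps} and was left open there. Abraham, Bonnet and Kubi\'s \cite{abk} conjectured a positive answer.

\begin{problem}\label{pb:bonnet}
Can every wqo be covered by countably many bqo's?
\end{problem}

Abraham \cite{abraham} showed that a poset with no infinite antichain is a countable union of chains if the rank of its poset of antichains is less than $\omega_1^2$. Chains do not suffice in general, by Perles' example $\omega_1\times\omega_1$ \cite{perles}. The closest work on Problem~\ref{pb:bonnet} that we know of is due to Abraham, Bonnet, D\v zamonja and Pouzet \cite{abdp}. They show that the wqo's having such a cover are closed under several operations, among them lexicographic sums and Dress--Schiffels products. Pouzet asked a stronger question, recorded in \cite{ap}.

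\begin{problem}\label{pb:pouzet}
Can every wqo be covered by countably many strengthenings of finite dimensional wqo's?
\end{problem}

\subsection{The results}

A map $f$ is {\em order-reflecting} if $f(x)\leq f(y)$ implies $x\leq y$. A poset with an order-reflecting map into a finite product of ordinals is bqo, and it is a strengthening of a finite dimensional wqo. Our main theorem therefore answers both problems positively.

\begin{theorem}\label{thm:main}
Let $P$ be a wqo of infinite cardinality $\kappa$. Then $P=\bigcup_{1\leq n<\omega}A_n$, where each $A_n$ has an order-reflecting map into the product $\kappa^n$. In particular, every wqo is a countable union of bqo's.
\end{theorem}

A finite union of bqo's is bqo, and $S_\omega(P)$ is bqo whenever $P$ is. So Theorem~\ref{thm:ps} is completed as follows.

\begin{corollary}
The least number of bqo's which cover a non-empty wqo $P$ is $1$ if $S_\omega(P)$ is bqo, and is $\aleph_0$ otherwise.
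\end{corollary}

Our second theorem strengthens the first case of this alternative. Let $\K(P)$ be the set of those ideals which, for some $y\in P$, are minimal among the non-principal ideals containing $y$. We order it by inclusion. If $P$ is wqo, these are the ideals of Cantor--Bendixson rank one, and $\K(P)$ embeds into $S_\omega(P)$; see Lemma~\ref{lem:K}.

\begin{theorem}\label{thm:structure}
Let $P$ be a wqo of infinite cardinality $\kappa$.
\begin{enumerate}[(a)]
\item There is an order-reflecting map from $P$ into $\kappa\times\kappa\times\I(\K(P))$.
\item Every countable subset of $P$ has an order-reflecting map into $\omega\times\omega\times(\K(P)\cup\{P\})$.
\end{enumerate}
\end{theorem}

No bqo hypothesis appears in this statement, and no barrier appears in its proof. Since a map defined on a barrier has countable range, Item (b) and Fact~\ref{fact:bqo} give the following corollary, which contains Theorem~\ref{thm:ps}.

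\begin{corollary}\label{cor:alpha}
Let $\omega\leq\alpha<\omega_1$. If $P$ is wqo and $\K(P)$ is $\alpha$-bqo, then $P$ is $\alpha$-bqo.
\end{corollary}

Call a poset {\em $n$-tame} if it is a strengthening of a poset which has dimension at most $n$ and no infinite antichain. Call it {\em tame} if it is $n$-tame for some integer $n$.

It is shown in \cite{ps} that the non-principal ideals of an interval order form a chain, and hence that wqo interval orders are bqo. If $P$ is wqo and $\K(P)$ is a chain, then $\I(\K(P))$ is well-ordered. Thus Item (a) gives more.

\begin{corollary}
A wqo whose non-principal ideals form a chain is $3$-tame. In particular, every wqo interval order is $3$-tame.
\end{corollary}

Well-foundedness can be removed from Theorem~\ref{thm:main}. The outcome is a substitute for Dilworth's theorem when antichains are finite but of unbounded size.

\begin{theorem}\label{thm:fac}
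Every poset with no infinite antichain is a countable union of tame subsets.
\end{theorem}

In Theorems~\ref{thm:main} and~\ref{thm:fac}, finitely many pieces do not suffice, because of Rado's poset. Two other possible improvements also fail.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}[(a)]
\item Some bqo of cardinality $\aleph_1$ is not a countable union of finite dimensional subsets.
\item Some wqo is, for no integer $k$, a countable union of $k$-tame subsets.
\end{enumerate}
\end{theorem}

\section{$\sigma$-directed ideals and Bonnet's problem}\label{sec:sigma}

\subsection{Basics}

An initial segment $I$ of a poset $P$ is a {\em $\sigma$-directed ideal} if every countable subset of $I$ has an upper bound in $I$. This applies to the empty subset, so $I\neq\emptyset$. Let $\J_\sigma(P)$ be the set of $\sigma$-directed ideals of $P$, ordered by inclusion.

The ideals of a wqo need not be wqo. The following diagonal argument shows that the $\sigma$-directed ones are.

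\begin{lemma}\label{lem:sigma}
If $P$ is wqo, then $\J_\sigma(P)$ is wqo and has cardinality at most $|P|+\aleph_0$.
\end{lemma}

\begin{proof}
Suppose that $(I_n)_{n<\omega}$ is a bad sequence in $\J_\sigma(P)$. For $n<m$ pick $x_{n,m}\in I_n\setminus I_m$. Let $x_n\in I_n$ be an upper bound of $\{x_{n,m}:m>n\}$. If $n<m$, then $x_n\notin I_m$ and $x_m\in I_m$, so $x_n\not\leq x_m$. Thus $(x_n)_{n<\omega}$ is a bad sequence in $P$, which is impossible. The bound on the cardinality holds because every initial segment of $P$ has the form $P\setminus\up F$ with $F$ finite.
\end{proof}

For the rest of this subsection and the next, $P$ is a wqo of uncountable cardinality $\kappa$. Set
\[
P_0:=P,\qquad P_{n+1}:=\J_\sigma(P_n).
\]
By Lemma~\ref{lem:sigma}, each $P_n$ is a wqo of cardinality at most $\kappa$. We regard the $P_n$ as pairwise disjoint. In particular, we do not identify an element with the principal ideal that it generates. Let $\Omega:=\bigcup_{n<\omega}P_n$, so that $|\Omega|=\kappa$.

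\subsection{Closed sets and levels}

For $n<\omega$ and a finite set $F\subseteq P_n$, set $I_n(F):=P_n\setminus\up F$. We choose a countable set $G_n(F)\subseteq\Omega$ as follows.
\begin{enumerate}
\item If $I_n(F)$ is $\sigma$-directed, then $G_n(F)$ is the one-element subset $\{I_n(F)\}$ of $P_{n+1}$.
\item Otherwise, $G_n(F)$ is a countable subset of $I_n(F)$ with no upper bound in $I_n(F)$.
\end{enumerate}
A set $M\subseteq\Omega$ is {\em closed} if $G_n(F)\subseteq M$ for every $n$ and every finite $F\subseteq M\cap P_n$. Each $X\subseteq\Omega$ is contained in a least closed set, its {\em closure}, which has cardinality at most $|X|+\aleph_0$. The union of a non-empty chain of closed sets is closed.

Closed sets play the part of elementary submodels, and filtering a structure by a continuous chain of them is a standard device. Their usefulness here comes from the next lemma: seen from a closed set, any element looks like a $\sigma$-directed ideal which belongs to that set.

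\begin{lemma}\label{lem:hull}
Let $M$ be closed and let $y\in P_n$. There is $H\in M\cap P_{n+1}$ such that $y\in H$ and every $x\in M\cap P_n$ which belongs to $H$ satisfies $x\leq y$.
\end{lemma}

\begin{proof}
Let $F$ be the set of minimal elements of $(M\cap P_n)\setminus\dn y$. It is finite since $P_n$ is wqo. Set $H:=I_n(F)$. No element of $F$ is below $y$, so $y\in H$. If $x\in M\cap P_n$ and $x\not\leq y$, then $x\in\up F$, so $x\notin H$.

Suppose that $H$ is not $\sigma$-directed. Then $G_n(F)$ is a subset of $H$ with no upper bound in $H$. As $M$ is closed, $G_n(F)\subseteq M\cap P_n$. By the previous paragraph, $y$ is an upper bound of $G_n(F)$ and lies in $H$, a contradiction. Hence $H\in P_{n+1}$ and $G_n(F)=\{H\}$. Since $M$ is closed, $H\in M$.
\end{proof}

\begin{lemma}\label{lem:levels}
There are maps $\ell:\Omega\to\kappa$ and $h:\{x\in\Omega:\ell(x)>0\}\to\Omega$ with the following properties.
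\begin{enumerate}[(a)]
\item For every $\xi<\kappa$, the set $\ell^{-1}(\xi)$ has cardinality less than $\kappa$.
\item If $x\in P_n$ and $\ell(x)>0$, then $h(x)\in P_{n+1}$ and $\ell(h(x))<\ell(x)$.
\item If $x,y\in P_n$, $0<\ell(x)<\ell(y)$ and $h(x)\subseteq h(y)$, then $x\leq y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Omega=\{z_\eta:\eta<\kappa\}$. For $\xi<\kappa$, let $M_\xi$ be the closure of $\{z_\eta:\eta<\xi\}$. These sets increase with $\xi$ and cover $\Omega$. We have $|M_\xi|\leq|\xi|+\aleph_0<\kappa$, whether $\kappa$ is regular or singular. If $\delta$ is a limit ordinal, then $\bigcup_{\xi<\delta}M_\xi$ is closed, hence equal to $M_\delta$.

Let $\ell(x)$ be the least $\xi$ such that $x\in M_\xi$. Then (a) holds, and $\ell(x)$ is either $0$ or a successor ordinal. If $\ell(y)=\beta+1$, let $h(y)$ be an ideal given by Lemma~\ref{lem:hull} for $y$ and $M_\beta$. Since $h(y)\in M_\beta$, Item (b) holds.

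Let $x,y$ be as in (c), with $\ell(y)=\beta+1$. Then $x\in M_\beta$ and $x\in h(x)\subseteq h(y)$. By the choice of $h(y)$, we get $x\leq y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

It is enough to cover $P$ by countably many sets, each having an order-reflecting map into some finite power of $\kappa$. Indeed, $\kappa^m$ embeds into $\kappa^n$ for $m\leq n$. So the sets can be given distinct and sufficiently large indices, and the remaining $A_n$ can be taken empty.

We argue by induction on $\kappa$, for all wqo's at once. A countable poset is covered by its singletons. Suppose that $\kappa$ is uncountable, and let $\ell$ and $h$ be given by Lemma~\ref{lem:levels}.

For $n<\omega$ and $\xi<\kappa$, the set $P_n\cap\ell^{-1}(\xi)$ is a wqo of cardinality less than $\kappa$. By the induction hypothesis (or trivially, if it is finite), it is the disjoint union of sets $L_{n,\xi,i}$, $1\leq i<\omega$, each with an order-reflecting map
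\[
\varphi_{n,\xi,i}:L_{n,\xi,i}\to\kappa^i.
\]
For $z\in L_{n,\xi,i}$, set $c(z):=i$ and $\varphi(z):=\varphi_{n,\xi,i}(z)$.

Let $x\in P$. Set $x_0:=x$, and set $x_{j+1}:=h(x_j)$ as long as $\ell(x_j)>0$. By Lemma~\ref{lem:levels}(b), $x_j\in P_j$ and the ordinals $\ell(x_j)$ decrease strictly. So the process stops at some $x_k$ with $\ell(x_k)=0$. The {\em colour} of $x$ is the finite sequence of integers $(c(x_0),\dots,c(x_k))$. There are only countably many colours.

Fix a colour $(c_0,\dots,c_k)$, and let $A$ be the set of elements of $P$ having this colour. Set $d:=\sum_{j\leq k}(1+c_j)$ and define $\Phi:A\to\kappa^d$ by
\[
\Phi(x):=\bigl(\ell(x_0),\varphi(x_0),\dots,\ell(x_k),\varphi(x_k)\bigr).
\]

\medskip\noindent
{\bf Claim.} If $x,y\in A$ and $\Phi(x)\leq\Phi(y)$, then $x_j\leq y_j$ in $P_j$ for every $j\leq k$.

\medskip
We use downward induction on $j$. We know that $\ell(x_j)\leq\ell(y_j)$ and $\varphi(x_j)\leq\varphi(y_j)$.

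\medskip\noindent
{\bf Case 1.} $\ell(x_j)=\ell(y_j)$. This is always the case for $j=k$. Let $\xi$ be the common value. Both $x_j$ and $y_j$ lie in $L_{j,\xi,c_j}$, on which $\varphi$ is order-reflecting. Hence $x_j\leq y_j$.

\medskip\noindent
{\bf Case 2.} $\ell(x_j)<\ell(y_j)$. Then $j<k$, so $\ell(x_j)>0$. The inequality $x_{j+1}\leq y_{j+1}$ is already known, and it says that $h(x_j)\subseteq h(y_j)$. Lemma~\ref{lem:levels}(c) yields $x_j\leq y_j$.

\medskip
This proves the claim. For $j=0$ it says that $\Phi$ is order-reflecting, which completes the induction. Finally, $\kappa^n$ is bqo, so each $A_n$ is bqo by Fact~\ref{fact:bqo}. \hfill$\Box$

\subsection{Two applications}

The hypothesis of Theorem~\ref{thm:ps} turns out to hold piecewise in every wqo. The argument below is adapted from the proof of \cite[Theorem 2.5]{abk}.

\begin{corollary}
If $P$ is wqo, then $\I(P)$ and $S_\omega(P)$ are countable unions of bqo's.
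\end{corollary}

\begin{proof}
Write $P=\bigcup_nA_n$ with each $A_n$ bqo. For a finite sequence $(n_1,\dots,n_m)$, the map $(x_1,\dots,x_m)\mapsto P\setminus\up\{x_1,\dots,x_m\}$ is order-preserving from $A_{n_1}\times\dots\times A_{n_m}$ into $\I(P)$. Its range is therefore bqo. These countably many ranges, together with $\{P\}$, cover $\I(P)$. For $S_\omega(P)$, pull this cover back along the order-reflecting map $C\mapsto\dn C$.
\end{proof}

A poset is {\em countably indivisible} if, whenever it is split into countably many parts, it embeds into one of them. It is noted in \cite{abdp} that a solution of Problem~\ref{pb:bonnet} would make every countably indivisible wqo a bqo. Theorem~\ref{thm:main} gives at once the following stronger statement.

\begin{corollary}
A countably indivisible wqo has an order-reflecting map into a finite product of ordinals.
\end{corollary}

\section{The ideals of rank one}\label{sec:rankone}

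\subsection{Approximating elements by ideals}

In this subsection $P$ is wqo. A non-principal ideal has no maximal element, and $\I(P)$ is well-founded. So if $y$ belongs to a non-principal ideal $J$, then $y\in I\subseteq J$ for some $I\in\K(P)$.

\begin{lemma}\label{lem:K}
Every member of $\K(P)$ is generated by a strictly increasing sequence. Moreover, $\K(P)$ is the set of isolated points of the space of non-principal ideals of $P$.
\end{lemma}

\begin{proof}
Let $I$ be minimal among the non-principal ideals containing $y$. There is a strictly increasing sequence in $I$ which starts at $y$. It generates a non-principal ideal, which equals $I$ by minimality.

Write $I=P\setminus\up G$ with $G$ finite. Then $I$ is the only non-principal ideal which contains $y$ and misses $G$, so it is isolated. Conversely, suppose that $I$ is the only non-principal ideal which includes a finite set $F$ and misses a finite set $G$. If $y\in I$ is an upper bound of $F$, then $I$ is minimal among the non-principal ideals containing $y$.
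\end{proof}

For a finite set $F\subseteq P$, let $E(F)$ be the set of $y\in P\setminus\up F$ such that every $I\in\K(P)$ containing $y$ meets $F$.

\begin{lemma}\label{lem:finite}
The set $E(F)$ is finite.
\end{lemma}

\begin{proof}
If not, it contains a strictly increasing sequence $(y_n)_{n<\omega}$. This sequence generates a non-principal ideal $J$, and $J\cap F=\emptyset$ because no $y_n$ lies in $\up F$. Pick $I\in\K(P)$ with $y_0\in I\subseteq J$. Then $I$ misses $F$, contradicting $y_0\in E(F)$.
\end{proof}

\subsection{Removing finitely many exceptions}

\begin{lemma}\label{lem:two}
Let $\kappa$ be an infinite cardinal and $V$ a set with $|V|\leq\kappa$. For each $x\in V$, let $N(x)$ be a finite subset of $V\setminus\{x\}$. There are maps $a,b:V\to\kappa$ such that
\[
y\in N(x)\ \Longrightarrow\ a(y)<a(x)\ \text{ or }\ b(y)<b(x).
\]
\end{lemma}

\begin{proof}
{\bf Case 1.} $V$ is countable. Choose finite sets $X_0\subseteq X_1\subseteq\cdots$ with union $V$, such that $N(x)\subseteq X_{n+1}$ for all $x\in X_n$. Set $L_0:=X_0$ and $L_{n+1}:=X_{n+1}\setminus X_n$. List $V$ in two ways:
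\[
L_1,L_0,L_3,L_2,L_5,L_4,\dots\qquad\text{and}\qquad L_0,L_2,L_1,L_4,L_3,\dots
\]
Inside each $L_n$, use some linear order in the first list and its reverse in the second. Let $a(x),b(x)<\omega$ be the positions of $x$ in the two lists.

Let $x\in L_n$ and $y\in N(x)\cap L_m$, so that $m\leq n+1$. If $|m-n|\leq1$, then $x$ and $y$ occur in opposite orders in the two lists. If $m\leq n-2$, then $y$ precedes $x$ in both. In either case the conclusion holds.

\medskip\noindent
{\bf Case 2.} $V$ is uncountable. Write $V=\{v_\xi:\xi<|V|\}$. Let $U_\xi$ be the least set which contains $v_\xi$ and includes $N(x)$ for each of its elements $x$. It is countable. The sets $V_\xi:=U_\xi\setminus\bigcup_{\eta<\xi}U_\eta$ partition $V$, and $N(x)\subseteq\bigcup_{\eta\leq\xi}V_\eta$ for $x\in V_\xi$.

Case 1, applied to $V_\xi$ and the sets $N(x)\cap V_\xi$, gives maps $a_\xi,b_\xi:V_\xi\to\omega$. For $x\in V_\xi$, set $a(x):=\omega\cdot\xi+a_\xi(x)$ and $b(x):=\omega\cdot\xi+b_\xi(x)$. These ordinals are less than $\kappa$. If $y\in N(x)$ lies in $V_\xi$, the conclusion holds by the choice of $a_\xi$ and $b_\xi$. If it lies in an earlier $V_\eta$, then $a(y)<a(x)$.
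\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}

(a) For $x\in P$, let $D(x):=\{I\in\K(P):x\notin I\}$. This is an initial segment of $\K(P)$. Set $N(x):=E(\{x\})$, which is finite by Lemma~\ref{lem:finite} and does not contain $x$. Let $a,b:P\to\kappa$ be given by Lemma~\ref{lem:two}.

Suppose that $a(x)\leq a(y)$, $b(x)\leq b(y)$ and $D(x)\subseteq D(y)$. The first two conditions give $y\notin E(\{x\})$. The third says that every member of $\K(P)$ containing $y$ contains $x$. By the definition of $E(\{x\})$, we must have $x\leq y$. Thus $x\mapsto(a(x),b(x),D(x))$ is order-reflecting.

\medskip\noindent
(b) We may assume that the subset is infinite. Enumerate it without repetition as $Q=\{q_i:i<\omega\}$. Say that $y\in Q$ is {\em $m$-free} if there is $I\in\K(P)$ such that
\begin{equation}\label{eq:free}
y\in I\qquad\text{and}\qquad I\cap\{q_i:i<m\}\subseteq\dn y.
\end{equation}
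If $y$ is not $m$-free, then $y\in E(F)$ for $F:=\{q_i:i<m\}\setminus\dn y$. For a given $m$ there are finitely many possible sets $F$. So, by Lemma~\ref{lem:finite}, all but finitely many elements of $Q$ are $m$-free.

Let $y=q_j$. If $y$ is not $0$-free, set $r(y):=P$. Otherwise take the largest $m\leq j$ such that $y$ is $m$-free, and let $r(y)$ be an ideal $I\in\K(P)$ satisfying (\ref{eq:free}) for this $m$. In both cases $y\in r(y)$.

\medskip\noindent
{\bf Claim.} For $x\in Q$, the set $N(x):=\{y\in Q:x\in r(y)\text{ and }x\not\leq y\}$ is finite.

\medskip
Let $x=q_i$. If $j>i$ and $y=q_j$ is $(i+1)$-free, then the integer $m$ used to define $r(y)$ exceeds $i$. By (\ref{eq:free}), $y\notin N(x)$. This covers all but finitely many $y$ and proves the claim.

Let $a,b:Q\to\omega$ be given by Lemma~\ref{lem:two}. If $a(x)\leq a(y)$, $b(x)\leq b(y)$ and $r(x)\subseteq r(y)$, then $y\notin N(x)$ and $x\in r(y)$. Hence $x\leq y$, and $x\mapsto(a(x),b(x),r(x))$ is order-reflecting. \hfill$\Box$

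\begin{remark}\rm
Both ordinal factors are needed. Let $P$ be the lexicographic sum along $\omega$ of antichains of sizes $1,2,3,\dots$ Then $\K(P)=\{P\}$. With a single ordinal factor, the targets in Theorem~\ref{thm:structure} would have no three-element antichain, whereas an order-reflecting map sends antichains to antichains of the same size. We do not know whether Item (b) holds for uncountable subsets, with $\kappa$ in place of $\omega$.
\end{remark}

\begin{remark}\rm
Under the stronger assumption that all of $S_\omega(P)$ is $\alpha$-bqo, it is proved in \cite{ps} that a wqo $P$ is $\alpha\omega$-bqo. This extra factor cannot be gained in Corollary~\ref{cor:alpha}. Indeed, let $P$ be obtained from Rado's poset $R$ by replacing each point with a copy of $\omega$. Then $P$ and $\K(P)\cong R$ are wqo, but $P$ contains $R$ and so is not $\omega^2$-bqo.
\end{remark}

\section{Posets with no infinite antichain}\label{sec:fac}

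Let $\T$ be the class of posets which are countable unions of tame subsets. We derive Theorem~\ref{thm:fac} from Theorem~\ref{thm:main} by a Hausdorff-type analysis. The method of Lemmas~\ref{lem:blocks} and~\ref{lem:inc} comes from Abraham and Bonnet \cite{ab} and from Abraham, Bonnet, Cummings, D\v zamonja and Thompson \cite{abcdt}. We give full proofs in the form that we need.

\begin{lemma}\label{lem:closure}
\begin{enumerate}[(a)]
\item Chains and wqo's belong to $\T$.
\item $\T$ is closed under subsets, duals and strengthenings. A poset covered by countably many subsets in $\T$ is in $\T$.
\item If $Q\in\T$ and $B_q\in\T$ for all $q\in Q$, then $\sum_{q\in Q}B_q\in\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Chains are $1$-tame, and wqo's belong to $\T$ by Theorem~\ref{thm:main}. Item (b) follows from the definitions.

For (c), reindex the covers, inserting empty sets if necessary, so that $Q=\bigcup_{m\geq1}Q_m$ and $B_q=\bigcup_{n\geq1}B_{q,n}$, with $Q_m$ being $m$-tame and $B_{q,n}$ being $n$-tame. The sum is covered by the sets $S_{m,n}:=\sum_{q\in Q_m}B_{q,n}$. Let $d:=\max(m,n)$. Weaken the order of $Q_m$ and of each $B_{q,n}$ to an order which has no infinite antichain and is an intersection of $d$ linear orders. Let $S$ be the lexicographic sum of the weakened posets.

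An antichain of $S$ meets finitely many summands, each in a finite set, so it is finite. For $i\leq d$, form the sum of the $i$-th linear orders of the summands along the $i$-th linear order of $Q_m$. The intersection of these $d$ linear orders is the order of $S$. Since $S_{m,n}$ is a strengthening of $S$, it is $d$-tame.
\end{proof}

\begin{lemma}\label{lem:blocks}
Let $P$ have no infinite antichain. There are a wqo $W\subseteq P$ and a partition $(B_w)_{w\in W}$ of $P$ such that $B_w\subseteq\dn w$ for all $w$, and $P$ is a strengthening of $\sum_{w\in W}B_w$.
\end{lemma}

\begin{proof}
We choose elements $w_\xi$ by recursion, with $w_\xi\notin\dn W_\xi$, where $W_\xi:=\{w_\eta:\eta<\xi\}$. This condition ensures that $w_\eta<w_\zeta$ implies $\eta<\zeta$. So each $W_\xi$ is well-founded, hence wqo, and $\I(W_\xi)$ is well-founded.

If $R_\xi:=P\setminus\dn W_\xi$ is empty, stop and set $W:=W_\xi$. Otherwise choose $w_\xi\in R_\xi$ for which $W_\xi\cap\dn w_\xi$ is minimal under inclusion, and set $B_{w_\xi}:=R_\xi\cap\dn w_\xi$. These sets partition $P$.

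Let $w_\eta<w_\xi$, $x\in B_{w_\eta}$ and $y\in B_{w_\xi}$. Since $y\in R_\xi$ and $y\leq w_\xi$, minimality gives $W_\xi\cap\dn y=W_\xi\cap\dn w_\xi$. This set contains $w_\eta$, so $x\leq w_\eta\leq y$.
\end{proof}

\begin{lemma}\label{lem:inc}
If $P$ has no infinite antichain and $\Inc(x)\in\T$ for every $x\in P$, then $P\in\T$.
\end{lemma}

\begin{proof}
Let $(u,v)$ denote the set $\{t\in P:u<t<v\}$. Write $x\preceq y$ if $(y,x)\in\T$.

\medskip\noindent
{\bf Claim 1.} The relation $\preceq$ is a total quasi-order, and $P$ is the lexicographic sum of its equivalence classes along a chain.

\medskip
If $x\preceq y$ fails, then $(y,x)$ is non-empty. So $y<x$, the set $(x,y)$ is empty, and $y\preceq x$. Thus $\preceq$ is reflexive and total. It is transitive because
\[
(z,x)\subseteq(z,y)\cup\{y\}\cup\Inc(y)\cup(y,x).
\]
If the class of $y$ is strictly below the class of $x$, then $x\preceq y$ fails, and so $y<x$.

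\medskip\noindent
{\bf Claim 2.} Every equivalence class $C$ belongs to $\T$.

\medskip
Fix $c\in C$, and let $C^+:=\{w\in C:w>c\}$ and $C^-:=\{w\in C:w<c\}$. For $w\in C^+$ we have $w\preceq c$, and $C^+\cap\dn w\subseteq(c,w)\cup\{w\}$. Hence $C^+\cap\dn w\in\T$. By Lemma~\ref{lem:blocks}, $C^+$ is a strengthening of a sum of members of $\T$ along a wqo. So $C^+\in\T$ by Lemma~\ref{lem:closure}. The same argument in the dual of $P$ gives $C^-\in\T$. The claim follows, since $C\subseteq C^-\cup\{c\}\cup\Inc(c)\cup C^+$.

\medskip
The two claims and Lemma~\ref{lem:closure} give $P\in\T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fac}]
Suppose that $Q_0$ has no infinite antichain and is not in $\T$. Given a subset $Q_n\notin\T$, Lemma~\ref{lem:inc} applied to $Q_n$ provides $x_n\in Q_n$ such that $Q_{n+1}:=Q_n\cap\Inc(x_n)$ is not in $\T$. The elements $x_n$ form an infinite antichain, a contradiction.
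\end{proof}

\section{Pieces with a prescribed dimension}\label{sec:examples}

\subsection{Strengthenings are needed}

Let $V:=\{(a,b,c):a<b<c<\omega_1\}$. Set
\[
(a,b,c)\leq(a',b',c')\quad\text{if}\quad\bigl(a\leq a',\ b\leq b'\text{ and }c\leq c'\bigr)\ \text{ or }\ b<a'.
\]
Either alternative implies $a\leq a'$ and $b\leq b'$, and the second makes both inequalities strict. Transitivity and antisymmetry follow from this. The order contains the product order, so $V$ is bqo.

Finite interval orders have unbounded dimension \cite{brt}. Hence the next proposition proves Theorem~\ref{thm:sharp}(a).

\begin{proposition}
If $V=\bigcup_{n<\omega}A_n$, then some $A_n$ contains a copy of every finite interval order.
\end{proposition}

\begin{proof}
Given $A\subseteq V$, call a pair $(a,b)$ {\em rich} if $(a,b,c)\in A$ for uncountably many $c$. Call $a$ {\em rich} if $(a,b)$ is rich for uncountably many $b$. Three applications of the pigeonhole principle give a set $A=A_n$ for which uncountably many $a$ are rich.

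Represent a given finite interval order by real intervals $[l_i,u_i]$, $i<N$, whose $2N$ endpoints are distinct. Choose reals $t_i$, larger than all the endpoints, such that $t_i>t_j$ exactly when $l_i<l_j$. Go through these $3N$ reals in increasing order, and assign to each a countable ordinal larger than those already assigned, as follows:
\begin{itemize}
\item to $l_i$, a rich $a_i$;
\item to $u_i$, an ordinal $b_i$ such that $(a_i,b_i)$ is rich;
\item to $t_i$, an ordinal $c_i$ such that $x_i:=(a_i,b_i,c_i)\in A$.
\end{itemize}
There are uncountably many candidates at each step, so this can be done.

The $a_i$ and the $c_i$ are in opposite orders. Hence the $x_i$ are pairwise incomparable for the product order. It follows that $x_i<x_j$ if and only if $b_i<a_j$, that is, if and only if $u_i<l_j$.
\end{proof}

\subsection{The dimension cannot be bounded}

Let $\Pi_n:=\omega_1\times\omega_2\times\dots\times\omega_n$. The lexicographic sum of the $\Pi_n$ along $\omega$ is wqo. So Theorem~\ref{thm:sharp}(b) follows from the next proposition.

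\begin{proposition}
If $\Pi_n$ is a countable union of $k$-tame subsets, then $k\geq n$.
\end{proposition}

\begin{proof}
Every countable subset of $\Pi_n$ is bounded above. Hence a countable union of non-cofinal subsets is not cofinal, and some $k$-tame subset $A$ is cofinal. By Fact~\ref{fact:tame}, there is an order-reflecting map $\varphi=(\varphi_1,\dots,\varphi_k)$ from $A$ into a product of $k$ ordinals. The wqo $\varphi(A)$ is a finite union of directed sets. So there is $D\subseteq A$, cofinal in $\Pi_n$, such that $\varphi(D)$ is directed. Let $\lambda_j$ be the cofinality of the chain $\varphi_j(D)$. It is $1$ or an infinite regular cardinal.

Suppose that $k<n$. Choose $i$ with $1\leq i\leq n$ such that $\omega_i$ differs from every $\lambda_j$. For $\xi<\omega_i$, pick $x_\xi\in D$ whose $i$-th coordinate is at least $\xi$.

Any family of $\aleph_i$ elements of $\varphi_j(D)$ has a subfamily of size $\aleph_i$ which is bounded in $\varphi_j(D)$. If $\lambda_j>\omega_i$, the whole family is bounded, and if $\lambda_j<\omega_i$, this follows from the regularity of $\omega_i$. Applying this $k$ times, we find an unbounded set $S\subseteq\omega_i$ and $z_1,\dots,z_k\in D$ such that $\varphi_j(x_\xi)\leq\varphi_j(z_j)$ for all $\xi\in S$ and all $j$.

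Choose $z\in D$ with $\varphi(z_j)\leq\varphi(z)$ for all $j$. For $\xi\in S$ we get $\varphi(x_\xi)\leq\varphi(z)$, hence $x_\xi\leq z$. Then the $i$-th coordinate of $z$ bounds $S$, a contradiction.
\end{proof}

\section{Index, notation, basic definitions and facts}\label{sec:index}

Throughout, ``countable'' includes ``finite'', and a quasi-ordered set is identified with its quotient poset. Subsets carry the induced order. Products, including the powers $\kappa^n$, are ordered componentwise.

\entry{$\dn X$, $\up X$, $\I(P)$, $\Inc(x)$, $S_\omega(P)$}
For $X\subseteq P$, we write $\dn X$ for the set of elements below or equal to some member of $X$, and we define $\up X$ dually. The {\em initial segments} are the sets $X$ with $X=\dn X$. Under inclusion they form the poset $\I(P)$. The elements incomparable to $x$ form the set $\Inc(x)$. The set $S_\omega(P)$ of strictly increasing $\omega$-sequences is quasi-ordered by {\em domination}: $C\leq C'$ when $\dn C\subseteq\dn C'$.

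\entry{Ideal, principal, rank one}
An {\em ideal} is an initial segment in which every finite subset, including the empty one, has an upper bound. It is {\em principal} if it has the form $\dn x$. Sets of ideals carry the topology induced by $2^P$. In the space of all ideals of a wqo, the isolated points are the principal ideals \cite{ps}. The isolated points of the remaining subspace are said to have {\em Cantor--Bendixson rank one}.

\entry{Bad sequence, wqo}
A sequence $(x_n)_{n<\omega}$ is {\em bad} if $x_n\not\leq x_m$ whenever $n<m$. A poset is {\em wqo} if it has no bad sequence. Equivalently, it is well-founded and has no infinite antichain.

\begin{fact}[see \cite{higman,fraisse}]
Let $P$ be wqo.
\begin{enumerate}[(a)]
\item Each subset of $P$ has finitely many minimal elements and is contained in the final segment that they generate.
\item Each infinite subset of $P$ contains a strictly increasing sequence.
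\item $\I(P)$ is well-founded, and each linear extension of $P$ is a well-order.
\item $P$ is a finite union of ideals.
\end{enumerate}
\end{fact}

\entry{Barrier, $\alpha$-bqo, bqo}
A {\em barrier} is an infinite family $B$ of finite subsets of $\omega$, none included in another, such that each infinite subset of $\bigcup B$ has an initial segment in $B$. Its {\em type} is its order type for the lexicographic order, a countable ordinal. For $s,t\in B$, write $s\lhd t$ if there is an infinite $X\subseteq\omega$ such that $s$ is an initial segment of $X$ and $t$ is an initial segment of $X\setminus\{\min X\}$.

A poset $P$ is {\em $\alpha$-bqo} if, for each barrier $B$ of type at most $\alpha$ and each $f:B\to P$, there are $s\lhd t$ with $f(s)\leq f(t)$. It is {\em bqo} if this holds for every countable $\alpha$. The $\omega$-bqo's are the wqo's. Rado's poset is wqo but not $\omega^2$-bqo.

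\begin{fact}[see \cite{milner,ps}]\label{fact:bqo}
Well-ordered sets are bqo, and $\I(P)$ is bqo if $P$ is. For $\omega\leq\alpha<\omega_1$, the class of $\alpha$-bqo's is closed under subsets, finite unions, finite products and order-preserving images. A poset with an order-reflecting map into an $\alpha$-bqo is $\alpha$-bqo.
\end{fact}

\entry{Strengthening, dimension, lexicographic sum}
A {\em strengthening} of a poset is a poset on the same set whose order contains the given one. A poset has {\em dimension} at most $n$ if its order is an intersection of $n$ linear orders. Equivalently, it embeds into a product of $n$ chains. In the {\em lexicographic sum} $\sum_{q\in Q}B_q$, elements of the same summand are compared in that summand, and elements of different summands are compared as their indices are in $Q$.

\begin{fact}\label{fact:tame}
A wqo is $n$-tame if and only if it has an order-reflecting map into a product of $n$ ordinals.
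\end{fact}

Indeed, an order-reflecting map on a poset is one-to-one. Pulling back the product order along it gives a weaker order, which is wqo and has dimension at most $n$. Conversely, a weakening of a wqo is well-founded, so it is wqo if it has no infinite antichain. If it is an intersection of $n$ linear orders, these are well-orders, and their rank functions give the required map.

\entry{Interval order}
An {\em interval order} is a poset isomorphic to a family of non-empty intervals of a chain, where $I<J$ means that $I$ lies entirely to the left of $J$. A finite interval order can be represented by closed real intervals with pairwise distinct endpoints.

\end{document}
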